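\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tS}{\mathtt{S}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\bs}{\backslash}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Her}{Her}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Res}{Res}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
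\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{An Ichino--Ikeda type formula for exterior square $L$-functions and the sign of their central values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the central value of the twisted exterior square $L$-function of a cusp form on $\U(m,m)$ as the squared absolute value of a period against a theta function, and deduce that this value is nonnegative. The results hold for every $m$, under local hypotheses. They come from a comparison of relative trace formulae, whose fundamental lemma is an identity between matrix Kloosterman integrals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/F$ be a quadratic extension of number fields with quadratic character $\eta$, and let $\mu$ be a Hecke character of $E$ extending $\eta$. Boisseau, Lu and Xue \cite{BLX2,BLX3} proved that for conjugate self-dual $\Pi_1,\Pi_2$ on $\GL_n(\bA_E)$ the value $L(\frac12,\Pi_1\times\Pi_2\otimes\mu^{-1})$ is computed by a Fourier--Jacobi period. When $\Pi_1=\Pi_2=\Pi$ this $L$-function breaks up as
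\[
L(s,\Pi,\mathrm{Sym}^2\otimes\mu^{-1})\,L(s,\Pi,\wedge^2\otimes\mu^{-1}).
\]
This paper is about the second factor.

\subsection{What is known about these central values?}
Both factors are real on the real line, and the Riemann hypothesis predicts that each is nonnegative at $s=\frac12$. Unconditional nonnegativity theorems are due to Lapid and Rallis \cite{LR} for standard $L$-functions and to Lapid \cite{La} for Rankin--Selberg convolutions. The refined Gan--Gross--Prasad formulae give further cases. The Fourier--Jacobi period, and its twisted variant studied in \cite{GGP,Wa}, see the two factors above only together. Since $\wedge^2\Pi$ is not known to be automorphic in general once $n\geq5$, the results on standard $L$-functions do not apply to it.

The philosophy of \cite{BZSV} suggests a period for the exterior square alone, namely a unitary form of the integral of Jacquet and Shalika \cite{JS}. We prove a formula for this period in all even ranks.

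\subsection{What is proved here?}
Fix a nontrivial character $\psi$ of $F\bs\bA$ and a nonzero $\tau\in E$ of trace zero. Let $G=\U(m,m)$ be the unitary group of $\sm{0}{1}{-1}{0}$. Put $n(X)=\sm{1}{X}{0}{1}$. Let $H\subset G$ consist of the elements $n(X)\diag(h,h)$ with $X\in\Her_m$ and $h\in\U(m)$. For $\phi$ in the Weil representation of $\U(m)$, with theta function $\theta(h,\phi)$, and for a cusp form $\varphi$ on $G$, put
\[
\Theta(n(X)\diag(h,h),\phi)=\psi(\tr X)\theta(h,\phi),\qquad
\cP(\varphi,\phi)=\int_{[H]}\varphi(g)\overline{\Theta(g,\phi)}\rd g .
\]
Thus $\cP$ integrates a nondegenerate Fourier coefficient of $\varphi$ over its stabilizer against a theta function.

Let $\pi$ be a cuspidal automorphic representation of $G(\bA)$. We assume the following.
\begin{itemize}
\item[(A1)] A place of $F$ splits in $E$ if it is Archimedean or dyadic, if one of $E/F$, $\psi$, $\mu$ is ramified there, or if $\tau$ is not a unit there.
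\item[(A2)] At each inert place $v$, the representation $\pi_v$ has a nonzero $G(\cO_v)$-fixed vector.
\item[(A3)] At some finite split place $v_1$, the representation $\pi_{v_1}$ is simple supercuspidal and $\mu$ is at most tamely ramified.
\end{itemize}
For example, (A1) holds for $F=\mathbb{Q}(\sqrt{-17})$, $E=F(i)$, $\tau=i$, the standard $\psi$, and $\mu$ pulled back from a character of $\mathbb{Q}(i)$ unramified outside $2$. Poincar\'e series provide representations satisfying (A2) and (A3) for every $m$.

Let $\Pi$ be the base change of $\pi$ to $\GL_{2m}(\bA_E)$. It is cuspidal by (A3). Let $\tS$ be a finite set of split places containing the places listed in (A1) and those where $\pi$ is ramified. For $v\in\tS$ we identify $G(F_v)$ with $\GL_{2m}(F_v)$, write $\mu_v=(\mu_1,\mu_1^{-1})$, and realize the Weil representation on Schwartz functions of a row vector. The local Jacquet--Shalika integral of a Whittaker function $W$ of $\pi_v$ is
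\[
Z_v(s,W,\Phi)=\int_{N_m\bs\GL_m}\int_{\mathfrak b_m\bs M_m}W(n(X)\diag(g,g))\,\psi(-\tr X)\,\Phi(e_mg)\,\mu_1(\det g)^{-1}|\det g|^{\frac12+s}\rd X\rd g .
\]
Here $\mathfrak b_m$ denotes the upper triangular matrices and $e_m=(0,\dots,0,1)$. Let $\langle W,W'\rangle$ be the usual inner product, given by integration over the mirabolic subgroup modulo its maximal unipotent subgroup.

\begin{theorem}\label{thm:main}
There is a constant $C>0$, depending only on $E/F$, $\psi$, $\tau$, $m$, $\tS$ and the measures, with the following property. Assume {\rm(A1)--(A3)}. Let $\varphi=\otimes\varphi_v\in\pi$ be nonzero, spherical outside $\tS$, and minimal at $v_1$ in the sense of Subsection~\ref{ss:v1}. Let $W_v$ be a Whittaker function corresponding to $\varphi_v$. Let $\phi=\otimes\phi_v$ be standard outside $\tS$. Then
\[
\frac{|\cP(\varphi,\phi)|^2}{\langle\varphi,\varphi\rangle}
=C\lim_{s\to0}\frac{L^{\tS}(\frac12+s,\Pi,\wedge^2\otimes\mu^{-1})}{L^{\tS}(1,\Pi,\As^+)}
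\prod_{v\in\tS}\frac{Z_v(s,W_v,\overline{\phi_v})\,\overline{Z_v(\bar s,W_v,\overline{\phi_v})}}{\langle W_v,W_v\rangle},
\]
where the expression under the limit is defined by meromorphic continuation.
\end{theorem}

The $L$-function in the denominator is the adjoint $L$-function of $\pi$.

\begin{theorem}\label{thm:sign}
Under {\rm(A1)--(A3)} we have $L^{\tS}(\frac12,\Pi,\wedge^2\otimes\mu^{-1})\geq0$. If $\pi_v$ is tempered for all $v\in\tS$, then the complete central value is nonnegative as well.
\end{theorem}

These theorems fall short of the general conjecture, and we have not been able to remove the local hypotheses. Conditions (A1) and (A2) are those of \cite{Wa}, while (A3) allows us to use a simple trace formula. We do not evaluate $C$, and we do not rewrite the local factors as integrals of matrix coefficients. Base change and multiplicity one for $G$ are taken from \cite{Mok}, so the two theorems are subject to the same provisos as that work. Part~1 does not depend on (A2) or (A3).

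\subsection{How does the comparison work?}
We compare the trace formula for $|\cP|^2$ with the trace formula on $\GL_{2m}(\bA_E)$ formed from the Jacquet--Shalika and Flicker--Rallis periods. On the open Bruhat cell the two geometric sides take the shape of D.~Wang's trace formulae for the twisted Gan--Gross--Prasad problem \cite{Wa}. However, her unit test functions are replaced by matrix Kloosterman integrals, which do not have compact support. The fundamental lemma, Theorem~\ref{thm:FL}, says that these integrals match. Its proof has three steps.
\begin{itemize}
\item Twisted matching commutes with the Godement--Jacquet Fourier transform.
\item The Hermitian Siegel series is a Jacquet--Rallis transfer of a series which counts submodules. This is where the spectral characterization of transfer in \cite{BLX2} is used.
\item The two Kloosterman integrals are Fourier transforms of coefficients of these two series.
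\end{itemize}

The twisted orbital integrals of Section~\ref{sec:orb}, and the reduction of their unit case to the Jacquet--Rallis fundamental lemma by a global choice of representatives, are due to Wang. We give the arguments in the form that we need. The global method of Section~\ref{sec:spec} is modeled on \cite{Cl,Ha,Le}. Proposition~\ref{prop:siegel} is a relative of the fundamental lemmas for spherical functions on Hermitian matrices in \cite{Le,LXZ}. For $m=1$, Theorem~\ref{thm:FL} is a classical identity of exponential sums, cf.~\cite{Ye}, and a Fourier transform leading to Kloosterman integrals occurs in \cite{Sa}.

\subsection{Notation and conventions}
Condition (A1) is in force throughout. Every local extension below is a completion of $E/F$. So it is either split, or it is inert with odd residue characteristic and unramified data.
\begin{itemize}
\item Galois conjugation is written $x\mapsto x^\cc$, and $g^*={}^tg^\cc$. Put $\psi_E=\psi\circ\Tr_{E/F}$ and $G_n=\Res_{E/F}\GL_n$. Put $S_n=\{s\in G_n\mid ss^\cc=1\}$. Row and column vectors form the spaces $F_m$ and $F^m$. The group $A_+=\mathbb{R}_{>0}$ is embedded in the center at the Archimedean places.

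\item Additive measures are self-dual. Measures on adelic groups are product measures, and hyperspecial subgroups have volume one. At a split place, unitary groups are identified with general linear groups by the first projection, and $G_n$ has the product measure.

\item Whittaker models for $\GL_{2m}$ refer to the standard basis reordered as $b_1,b_{m+1},b_2,b_{m+2},\dots$ The corresponding maximal unipotent subgroup is $N$, with its standard character defined by $\psi$ or $\psi_E$. Put $\varepsilon=\diag(1_m,-1_m)$.

\item At a finite place, $\cO$ is the ring of integers, $\varpi$ is a uniformizer, and $q$ is the size of the residue field. Let $I_n\subset\GL_n(\cO)$ be the standard pro-$p$ Iwahori subgroup. Let $\rr_n$ be the matrix with ones on the superdiagonal and $\varpi$ in the lower left corner. For $\psi_0$ of conductor $\varpi\cO$ put
\[
\chi_n(u)=\psi_0(u_{12}+\dots+u_{n-1,n}+\varpi^{-1}u_{n1}),\quad u\in I_n,
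\]
and $\chi_1=1$. The element $\rr_n$ normalizes $(I_n,\chi_n)$. The elements of $\rr_nI_n$ have Eisenstein characteristic polynomials.

\item For $n\geq2$, an irreducible representation containing $\chi_n$, for some choice of $\varpi$, is supercuspidal and is called simple. Its $\chi_n$-eigenspace is a line, cf.~\cite{KL}.
\end{itemize}

\part{Matching and the fundamental lemma}

\section{Twisted orbital integrals}\label{sec:orb}

In this section $F$ is local.

\subsection{Weil representations}
Let $V$ be a Hermitian space of dimension $m$. Let $\rho$ be the irreducible unitary Heisenberg representation with
\[
\rho(v)\rho(v')=\psi_E(\tau\langle v,v'\rangle)\rho(v+v').
\]
The group $\U(V)$ acts on its smooth vectors by the Weil representation $\omega$ attached to $\mu$. This representation is compatible with orthogonal sums and with restriction of scalars, cf.~\cite{HKS,GGP}. Put
\[
(\phi\otimes\overline{\phi'})^\ddag(v)=(\rho(v)\phi,\phi').
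\]
This defines a $\U(V)$-equivariant map $\omega\otimes\overline\omega\to\cS(V)$, which is bijective if $F$ is non-Archimedean.

Suppose $E=F\times F$ and $\tau=(\tau_1,-\tau_1)$. Write $v=(y,{}^tx)$ with $y\in F^m$ and $x\in F_m$. We use the following model on $\cS(F_m)$, which also fixes our normalization of $\omega$:
\begin{equation}\label{eq:model}
\rho(v)\phi(z)=\psi(-2\tau_1(z+x/2)y)\phi(z+x),\qquad
\omega(h)\phi(z)=\mu_1(\det h)|\det h|^{\frac12}\phi(zh).
\end{equation}

On the linear side, for $\Phi\in\cS(E_m)$, $g\in G_m(F)$, $x\in F_m$ and $y\in F^m$, put
\[
R(g)\Phi(w)=\mu(\det g)^{-1}|\det g|_E^{\frac12}\Phi(wg),\qquad
\Phi^\dag(x,y)=\int_{F_m}\Phi(z+\tau x)\psi(zy)\rd z .
\]
If $g\in\GL_m(F)$, then $(R(g)\Phi)^\dag(x,y)=\eta(\det g)\Phi^\dag(xg,g^{-1}y)$.

\subsection{Orbits and matching}
A \emph{parameter} is a triple $\xi=(P,\alpha,\lambda)$ of the following kind.
\begin{itemize}
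\item $P\in F[T]$ is monic and separable of degree $m$, with $P(0)\neq0$. We put $L=F[T]/(P)$ and $L_E=L\otimes E$, and we let $L^1\subset L_E^\times$ be the torus of elements of norm one.
\item $\alpha\in L_E$ satisfies $\alpha\alpha^\cc=T$.
\item $\lambda:L\to F$ is a linear form for which the pairing $\lambda(uu')$ is nondegenerate.
\end{itemize}

A \emph{linear realization} of $\xi$ is a triple $(A,x,y)\in M_m(F)\times F_m\times F^m$ such that $A$ has characteristic polynomial $P$ and $xu(A)y=\lambda(u)$ for all $u\in L$. It is unique up to $\GL_m(F)$. Let $\Delta(A,x)$ be the determinant with rows $x,xA,\dots,xA^{m-1}$.

A \emph{unitary realization} is a triple $(V,A,v)$ such that $A$ is self-adjoint with characteristic polynomial $P$ and $\langle u(A)v,v\rangle=\lambda(u)$. It is unique up to isomorphism. In both cases we write $a=\alpha(A)$.

A linear test function is an element $k'_+$ of $C_c^\infty(G_m(F))\otimes\cS(E_m)$. A unitary test function $k_+$ is a family of elements of $C_c^\infty(\GL(V))\otimes\omega\otimes\overline\omega$, one for each isomorphism class of $V$. On pure tensors define
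\begin{align*}
O(\xi,k'_+)&=\eta(\Delta(A,x))\int_{G_m(F)}k'(g^{-1}ag^\cc)\,(R(g)\Phi)^\dag(x,y)\rd g,\\
O(\xi,k_+)&=\int_{\U(V)^2}k^V(h'^{-1}ah)\,(\omega(h)\phi\otimes\overline{\omega(h')\phi'})^\ddag(v)\rd h\rd h'.
\end{align*}
The orbits of $a$ are closed, with stabilizers $L^\times$ and $L^1$. These tori act freely on $(x,y)$ and on $v$, with closed orbits. Hence the integrals converge. They do not depend on the realization, and they are locally constant in $\xi$ if $F$ is non-Archimedean.

We say that $k_+$ and $k_+'$ \emph{match} if their orbital integrals agree for all $\xi$. We say that they \emph{match weakly} if, for each $P$ that occurs in a parameter, there is a nonempty open set of $\alpha$ on which the orbital integrals agree for all $\lambda$.

\subsection{The split case}
Let $E=F\times F$. We call $k\otimes\phi\otimes\overline{\phi'}$ and $k'\otimes\Phi$ \emph{associated} if
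\[
k'(\gamma_1,\gamma_2)=k(\gamma_1,{}^t\gamma_2),\qquad \Phi=\overline{\phi'}\otimes\phi .
\]
We extend this notion linearly.

\begin{lemma}\label{lem:split}
The orbital integrals of associated functions have the same integrand. In particular, associated functions match.
\end{lemma}

\begin{proof}
Put $g=(h',h)$. Transposition of the second component turns $h'^{-1}ah$ into $g^{-1}ag^\cc$, and $R(g)\Phi=\overline{\omega(h')\phi'}\otimes\omega(h)\phi$. By \eqref{eq:model},
\[
\Phi^\dag(x,y)=\int\overline{\phi'(z+\tau_1x)}\phi(z-\tau_1x)\psi(zy)\rd z
=(\phi\otimes\overline{\phi'})^\ddag\bigl(-y/2\tau_1,\,-2\tau_1\,{}^tx\bigr).
\]
The rescaling of $(x,y)$ does not change $\lambda$.
\end{proof}

\subsection{The inert case}
Let $V_0=E^m$ with its standard form, and let $\Lambda=\cO_E^m$. The \emph{standard} vector $\phi_0$ is a unit vector fixed by $\rho(\Lambda)$. It is fixed by $\U(m)(\cO)$, and $(\phi_0\otimes\overline{\phi_0})^\ddag=\id_\Lambda$. Let $\Phi_0$ be the characteristic function of the integral row vectors. The same definitions apply at unramified split places.

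We regard a function $k$ on $G_m(F)$ as the unitary test function equal to $k\otimes\phi_0\otimes\overline{\phi_0}$ on $V_0$ and to zero on the other space. We regard $k'$ as $k'\otimes\Phi_0$. For functions that are compactly supported only on each set $\{\val\det=r\}$, matching means that all these restrictions match.

For $\beta'\in\cS(M_m(F))$ and $\beta\in\cS(\Her_m)$ consider the Jacquet--Rallis integrals
\begin{equation}\label{eq:JR}
\eta(\Delta(A,x))\int_{\GL_m(F)}\beta'(g^{-1}Ag)\Phi_0^\dag(xg,g^{-1}y)\eta(\det g)\rd g,
\qquad
\int_{\U(V_0)}\beta(h^{-1}Ah)\id_\Lambda(h^{-1}v)\rd h .
\end{equation}
The second is interpreted as zero if $V\not\simeq V_0$. We write $\beta'\sim\beta$ if the two integrals agree for all $(P,\lambda)$, and we use two known facts.
\begin{itemize}
\item The characteristic functions of the integral matrices are related by $\sim$. This is the Jacquet--Rallis fundamental lemma \cite{Yun,BP}, cf.~\cite[Theorem~4.8]{BLX2}.
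\item If $\beta'\sim\beta$, then $\widehat{\beta'}\sim\widehat\beta$ for the Fourier transforms with kernel $\psi(\tr YZ)$. This is due to Zhang \cite{Zh1}, cf.~\cite[Theorem~4.6]{BLX2}. The constant in that theorem is $1$ here, by the previous item.
\end{itemize}

\begin{lemma}\label{lem:unit}
Let $\beta\in\cS(\Her_m)$ and $\beta'\in\cS(M_m(E))$ be supported on integral matrices, and invariant under conjugation by $\U(m)(\cO)$ and $G_m(\cO)$ respectively. Assume that $\beta'|_{M_m(F)}\sim\beta$. Put
\[
k(\gamma)=\id_{G_m(\cO)}(\gamma)\beta(\gamma^*\gamma),\qquad
k'(\gamma)=\id_{G_m(\cO)}(\gamma)\beta'(\gamma\gamma^\cc).
\]
The orbital integrals of $k$ and $k'$ vanish unless $P\in\cO[T]$ and $P(0)\in\cO^\times$. For such $P$ they agree whenever $\alpha\in\cO_E[T]/(P)$. Hence $k$ and $k'$ match weakly. In particular, $\id_{G_m(\cO)}$ matches itself weakly.
\end{lemma}

\begin{proof}
On the support of the integrands, $h^{-1}Ah$ and $g^{-1}Ag$ lie in $G_m(\cO)$. This gives the vanishing statement.

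Suppose that $\alpha$ is integral. It is then a unit, so $h^{-1}ah$ and $g^{-1}ag$ also lie in $G_m(\cO)$. On the unitary side this forces $h'\in h\U(m)(\cO)$. On the linear side it forces $g^{-1}g^\cc\in G_m(\cO)$, that is, $g\in\GL_m(F)G_m(\cO)$. The orbital integrals therefore reduce to \eqref{eq:JR}.

Finally, integral $\alpha$ exist, because the norm of a quadratic \'etale extension of a finite $\cO$-algebra is surjective on units.
\end{proof}

\begin{lemma}\label{lem:exist}
Let $F$ be non-Archimedean and let $\xi_0=(P_0,\alpha_0,\lambda_0)$ be a parameter. There are weakly matching test functions, associated in the split case, whose orbital integrals at $\xi_0$ both equal $1$.
\end{lemma}

\begin{proof}
Use the numbers $\lambda(T^i)$, $0\leq i<m$, as coordinates on $\lambda$. Let $U$ be a small compact open neighborhood of $\lambda_0$, and let $(V,A,v)$ realize $\xi_0$. The map from cyclic vectors of $A$ to forms $\lambda$ is a submersion whose fibers are $L^1$-orbits. So there is an $\Omega\in\omega\otimes\overline\omega$ such that $\Omega^\ddag$ is supported on cyclic vectors and has fiber integrals $\id_U$.

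Let $K\subset\U(V)^2$ be a compact open subgroup fixing $\Omega$. Choose $k^V$ supported so close to $a$ that its support meets no other orbit with polynomial $P_0$, and that $k^V(h'^{-1}ah)\neq0$ implies $(h',h)\in L^1K$. Normalize its integral over the orbit to be $1$. Then $O((P_0,\alpha_0,\lambda),k^V\otimes\Omega)=\id_U(\lambda)$. This settles the split case. In the inert case, make the same construction on the linear side.

These support properties persist for $(P,\alpha)$ near $(P_0,\alpha_0)$. For such $(P,\alpha)$, both orbital integrals therefore vanish outside a fixed compact set of nondegenerate $\lambda$. By local constancy they both equal $\id_U(\lambda)$ once $(P,\alpha)$ is close enough to $(P_0,\alpha_0)$. Multiply both test functions by the characteristic function of a small neighborhood of $P_0$. The map $(P,\alpha)\mapsto P$ is open, so the resulting functions match weakly.
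\end{proof}

\section{Geometric distributions}\label{sec:geo}

We return to the number field. Let $k_+$ and $k'_+$ be products of local test functions. We assume that they are associated at all split places and equal to $\id_{G_m(\cO_v)}$ almost everywhere. We also assume that they are \emph{elliptic} at some finite split place. This means that $\gamma_1\gamma_2$ has irreducible characteristic polynomial for all $(\gamma_1,\gamma_2)$ in the support of $k'$ at that place.

Let $E(g,\Phi)$ be the value at $s=0$ of the mirabolic Eisenstein series
\[
\int_{A_+}\sum_{w\in E_m,\,w\neq0}(R(zg)\Phi)(w)\,|\det zg|_E^s\rd z .
\]
Writing the formulae for pure tensors, we define
\begin{align*}
I(k'_+)&=\int_{A_+\bs[G_m]}\sum_{\gamma\in G_m(F)}k'(g^{-1}\gamma g^\cc)E(g,\Phi)\rd g,\\
J(k_+)&=\sum_V\int_{[\U(V)]^2}\sum_{\gamma\in\GL(V)}k^V(h'^{-1}\gamma h)\theta(h,\phi)\overline{\theta(h',\phi')}\rd h\rd h'.
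\end{align*}
Sorting by the characteristic polynomial $P$ of $\gamma\gamma^\cc$ or $\gamma^*\gamma$ gives finite sums $I=\sum I_P$ and $J=\sum J_P$. For each $P$ that contributes, $L$ is a field not containing $E$. So $[L^1]$ and $A_+L^\times\bs\bA_L^\times$ are compact, and the integrands above have compact support.

\begin{prop}\label{prop:geo}
Let $P$ be irreducible at the elliptic place.
\begin{enumerate}
\item If $T$ is not a norm from $L_E$, then $I_P=J_P=0$.
\item Suppose $T=\alpha\alpha^\cc$ with $\alpha\in L_E$, and fix the test functions at the finite places. Then $I_P=J_P$ for all choices of associated Archimedean test functions if and only if
\[
c(\lambda):=\prod_{v<\infty}O((P,\alpha,\lambda),k'_{+,v})-\prod_{v<\infty}O((P,\alpha,\lambda),k_{+,v})
\]
vanishes for every nonzero linear form $\lambda:L\to F$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) On the linear side, after a twisted conjugation we may assume that $A=\gamma\gamma^\cc$ lies in $\GL_m(F)$, cf.~\cite[Chapter~1, Lemma~1.1]{AC}. Then $\gamma$ commutes with $A$, so $T$ is a norm. Thus $I_P$ is an empty sum.

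On the unitary side, the stabilizer of $\gamma$ is $\{(\gamma z\gamma^{-1},z)\mid z\in L^1\}$. The two projections realize $L^1$ as the unitary group of two Hermitian lines over $L_E$ whose forms differ by the factor $T$. By the Hasse norm theorem these lines are not isomorphic at some place of $L$. By theta dichotomy for $\U(1)$ \cite{HKS}, their Weil representations at that place have no character in common. Hence the integral over $[L^1]$ vanishes.

(2) Fix $A\in M_m(F)$ with characteristic polynomial $P$. Unfolding gives
\begin{equation}\label{eq:IP}
I_P=\int_{\bA_L^\times\bs G_m(\bA)}k'(g^{-1}ag^\cc)\,\ell'\bigl((R(g)\Phi)^\dag\bigr)\rd g,
\end{equation}
where
\[
\ell'(\Psi)=\int_{L^\times\bs\bA_L^\times}\ \sum_{(x,y)\in F_m\times F^m}\Psi(xz,z^{-1}y)\,\eta(\det z)\rd z .
\]
In $\ell'$ one integrates first over the ideles of norm one and then over $A_+$. To justify this, note that $\eta\circ\det$ is nontrivial on the ideles of norm one. So the term $w=0$ may be restored in the Eisenstein series, and the inner integral decreases rapidly at both ends of $A_+$, as in Tate's thesis. Partial Poisson summation then gives the formula.

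On the unitary side, Poisson summation gives $\theta(1,\phi)\overline{\theta(1,\phi')}=\sum_{v\in V}(\phi\otimes\overline{\phi'})^\ddag(v)$. Therefore
\[
J_P=\sum_{(V,A)}\int_{L^1(\bA)\bs\U(V)(\bA)^2}k^V(h'^{-1}ah)\,\ell\bigl((\omega(h)\phi\otimes\overline{\omega(h')\phi'})^\ddag\bigr)\rd h\rd h',
\qquad
\ell(\Psi)=\int_{[L^1]}\sum_{v\in V}\Psi(z^{-1}v)\rd z .
\]
The sum is over isomorphism classes of pairs with $A$ self-adjoint of characteristic polynomial $P$, and only finitely many terms are nonzero.

The outer integrals have compact support. Carry out their non-Archimedean parts, using cutoff functions along the tori. This produces Schwartz functions $\Psi'_f$ and $\Psi_f^{V,A}$ on the finite adeles. The Archimedean parts coincide by Lemma~\ref{lem:split}. Identifying $F_m\times F^m$ with $L^2$, we obtain
\[
I_P-J_P=\int_{L_\infty^\times\bs G_m(F_\infty)}k'_\infty(g^{-1}ag^\cc)\,\mathcal D\bigl((R(g)\Phi_\infty)^\dag\bigr)\rd g,
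\qquad
\mathcal D(\Psi)=\ell'(\Psi\otimes\Psi'_f)-\sum_{(V,A)}\ell(\Psi\otimes\Psi_f^{V,A}).
\]
Here $\mathcal D$ is a tempered distribution on $L_\infty^2$, invariant under $(x,y)\mapsto(xz,z^{-1}y)$ for $z\in L_\infty^\times$.

Identify linear forms on $L$ with elements of $L$ by the trace. Then $(x,y)\mapsto\lambda$ and $v\mapsto\lambda$ are binary quadratic forms over $L$, and they agree at infinity. Every $\lambda\neq0$ comes from exactly one rational orbit on each side. Hence
\[
\mathcal D=\mathcal D_0+\sum_{\lambda\neq0}c(\lambda)O_\lambda ,
\]
where $O_\lambda$ is integration over the $L_\infty^\times$-orbit with invariant $\lambda$, and $\mathcal D_0(\Psi)$ depends only on the restriction of $\Psi$ to the cone $\lambda=0$.

Suppose that $I_P=J_P$ for all Archimedean data. The function $k'_\infty(g^{-1}ag^\cc)$ is an arbitrary test function on the quotient, and the available $\Phi_\infty$ span a dense subspace. So $\mathcal D=0$. The $\lambda$ with $c(\lambda)\neq0$ lie in a lattice of $L_\infty$, and it follows that $c=0$.

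Suppose conversely that $c=0$. Let $\SL_2(\bA_L)$ act through the Weil representations of the binary quadratic forms above. These commute with the tori. By Poisson summation, $\ell$ and $\ell'$ are $\SL_2(L)$-invariant. So $\mathcal D$ is invariant under a congruence subgroup of $\SL_2(L)$. Since $\mathcal D=\mathcal D_0$, it is also invariant under the upper unipotent subgroup of $\SL_2(L_\infty)$. These two groups generate $\SL_2(L_\infty)$.

Fix an Archimedean place $w$ of $L$. After a partial Fourier transform, $\SL_2(L_w)$ acts linearly on $L_w^2$. Its invariant distributions are spanned by the Dirac and Lebesgue measures. The torus $L_w^\times$ acts on these two by the nontrivial characters $|z|^{\pm1}$. Hence $\mathcal D=0$.
\end{proof}

\begin{coro}\label{cor:geo}
If $k_+$ and $k'_+$ match weakly at all inert places, then $I(k'_+)=J(k_+)$.
\end{coro}

\begin{proof}
We first claim that the rational points of $L^1$ are dense in the restricted product of the groups $L^1(F_v)$ over the inert places $v$. Consider an automorphic character of $L^1$ that is trivial at all split places of $F$. Its pullback under the surjection $z\mapsto z/z^\cc$ is a Hecke character of $L_E$ which is trivial at almost all places of degree one. So it is trivial, and the claim follows.

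Now let $P$ be such that $T$ is a norm. At each inert place, weak matching provides an open set of $\alpha$. By Lemma~\ref{lem:unit}, at almost all places we may take the set of all integral $\alpha$. By the claim, some global $\alpha$ lies in all these sets. For this $\alpha$ we have $c=0$, and Proposition~\ref{prop:geo} applies.
\end{proof}

\section{A spectral criterion for matching}\label{sec:spec}

Fix an inert place $v_0$. By \emph{auxiliary data} we mean test functions at the places $v\neq v_0$, as in Section~\ref{sec:geo}, which match weakly at the inert places and are cuspidal at the elliptic place.

For a unitary cuspidal representation $\sigma$ of $G_m(\bA)$, let $I_\sigma$ and $J_\sigma$ be the distributions obtained from $I$ and $J$ by replacing the automorphic kernel with its $\sigma$-component. In the presence of auxiliary data the kernels are cuspidal. So we have absolutely convergent expansions
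\[
I=\int I_\sigma\rd\sigma,\qquad J=\int J_\sigma\rd\sigma
\]
over a countable union of lines $\{\sigma\otimes|\det|^{it}\}$, and the integrands are continuous.

\begin{prop}\label{prop:spec}
For $k,k'\in C_c^\infty(G_m(F_{v_0}))$ the following are equivalent.
\begin{enumerate}
\item $k$ and $k'$ match weakly.
\item $I_\sigma=J_\sigma$ for all $\sigma$, whenever $k$ and $k'$ are completed by auxiliary data.
\item $k$ and $k'$ match.
\end{enumerate}
\end{prop}

\begin{proof}
Clearly (3) implies (1).

Assume (1). At finitely many of the split places where the data are unramified, replace the unit on both sides by a spherical function. Spherical functions are invariant under transposition, so the data remain associated and Corollary~\ref{cor:geo} still applies. Both $I_\sigma$ and $J_\sigma$ get multiplied by the Hecke eigenvalue.

By the Stone--Weierstrass theorem, the finite measure $(I_\sigma-J_\sigma)\rd\sigma$ has zero image in the space of Satake parameters at these split places. By Ramakrishnan's theorem \cite{Ra}, a cuspidal representation of $\GL_m(\bA_E)$ is determined by its components above almost all split places. So the measure itself vanishes, and (2) follows by continuity.

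Assume (2), and let $\xi_0$ be a parameter at $v_0$. Choose a finite split place $v'$. At $v'$ take the linear function $k_1\otimes k_2$, where $k_1$ is supported on $\rr_mI_m$ with $k_1(\rr_mu)=\chi_m(u)$, and $k_2$ is the idempotent of a small compact open subgroup. This function is cuspidal and elliptic.

The function $h\mapsto k_1(h^{-1}\rr_mh)$ is the characteristic function of $B=F_{v'}^\times\rr_m^{\mathbb Z}I_m$. Hence, for $a=(\rr_m,1)$ and $k_2$ of small enough support, the orbital integral equals
\[
\int_B(\phi\otimes\overline{\phi'})^\ddag(h^{-1}v)\rd h .
\]
This is nonzero for suitable $\phi$ and $\phi'$, because $\ddag$ is surjective. Let $\xi'$ be a parameter at $v'$ where it is nonzero.

Parameters satisfy weak approximation. Indeed, one approximates the coefficients of $P$, $\alpha$ and $\lambda$ independently, and then takes $\alpha\alpha^\cc$ as the new generator of the algebra. So we may choose a global parameter $\xi$ close to $\xi_0$ and to $\xi'$.

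At almost all places, the orbital integrals of the unit functions at $\xi$ equal $1$. At the remaining finite places other than $v_0$ and $v'$, use the functions of Lemma~\ref{lem:exist}. By (2) we have $I=J$ for all Archimedean data. Multiplying these data by smooth functions of $P$, we obtain $I_P=J_P$ for all Archimedean data. Proposition~\ref{prop:geo} then gives $O(\xi,k)=O(\xi,k')$. By local constancy the same holds at $\xi_0$.
\end{proof}

For $k\in\cS(M_m(E_{v_0}))$ and $\gamma\in G_m(F_{v_0})$ put
\[
\mathcal Fk(\gamma)=\int_{M_m(E_{v_0})}k(a)\psi_E(\tr\gamma^{-1}a)\rd a .
\]

\begin{coro}\label{cor:fourier}
At every inert place the following hold.
\begin{enumerate}
\item The function $\id_{M_m(\cO_E)}$ matches itself.
\item If $k,k'\in\cS(M_m(E))$ match weakly, then $\mathcal Fk$ and $\mathcal Fk'$ match.
\end{enumerate}
\end{coro}

\begin{proof}
(1) Criterion (2) of Proposition~\ref{prop:spec} holds for the unit, by Lemma~\ref{lem:unit}. Multiplying by Hecke eigenvalues, we see that it holds for every spherical function. Apply this to the restrictions of $\id_{M_m(\cO_E)}$ to the sets $\{\val\det=r\}$.

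(2) Fix $\sigma$ and auxiliary data. Let $K$ be a compact open subgroup under which $k$ and $k'$, and hence their transforms, are bi-invariant. On $K$-bi-invariant functions $f$ at $v_0$, both $I_\sigma$ and $J_\sigma$ are linear forms in the operator $\sigma_{v_0}(f)$ on the finite dimensional space $\sigma_{v_0}^K$.

The functional equation of \cite{GJ} is an identity of operator-valued rational functions of $q^{-2s}$:
\[
\int\mathcal Fk(g)\,\sigma_{v_0}(g)|\det g|_E^{s-m}\rd g=\Gamma(s)\int k(g)\,\sigma_{v_0}(g)|\det g|_E^{s}\rd g .
\]
The scalar $\Gamma(s)$ does not depend on $k$. Apply $J_\sigma$ to this identity, and apply $I_\sigma$ to the same identity for $k'$. The right sides agree, by Proposition~\ref{prop:spec} applied to each Laurent coefficient. Hence the Laurent coefficients of the left sides agree. This is criterion (2) for the restrictions of $\mathcal Fk$ and $\mathcal Fk'$ to the sets $\{\val\det=r\}$.
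\end{proof}

\section{The fundamental lemma}

In this section we work at an inert place. Functions depending on the variable $t$ are formal power series with Schwartz coefficients, and statements about them are understood coefficientwise.

\subsection{Siegel series}
For $Y\in M_m(E)$, let $\nu(Y)$ be the length of $\Lambda/(\Lambda\cap Y^{-1}\Lambda)$. This is also the length of $(\Lambda+Y\Lambda)/\Lambda$. For $Z\in\Her_m$ put
\[
b(t,Z)=\sum_jb_j(Z)t^j=\int_{\Her_m}t^{\nu(Y)}\psi(\tr YZ)\rd Y,
\qquad
D(t,Z)=\frac{b((-q)^{-m}t,Z)}{b((-q)^{-m}t,1)} .
\]
These series vanish unless $Z$ is integral. The series $D$ is the normalized local Siegel series. It does not change when a unimodular block is added to $Z$. For invertible $Z$ this can be read off from \cite[Theorem~3.5.1]{LZ}, and the general case follows by local constancy.

For $Z\in M_m(\cO_E)$ with elementary divisors $\varpi^{z_i}$, where $0\leq z_i\leq\infty$, let $n_j(Z)$ be the number of submodules of colength $j$ in $\bigoplus_i\cO/\varpi^{z_i}$. Put
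\[
Q(t,Z)=\sum_jn_j(Z)(-t)^j,
\]
and $Q(t,Z)=0$ if $Z$ is not integral.

\begin{prop}\label{prop:siegel}
We have $Q(t,\cdot)|_{M_m(F)}\sim D(t,\cdot)$.
\end{prop}

\begin{proof}
We write $\doteq$ for equality up to a factor in $1+t\mathbb{C}[[t]]$ which does not depend on the point. Put $t_1=(-1)^{m-1}t$.

\emph{Step 1: the Hecke algebra.} For a spherical function $f$ on $G_m(F)$, define a function on $S_m(F)$ by
\[
\widetilde f(g(g^\cc)^{-1})=\int_{\GL_m(F)}f(gg')\mu(\det gg')^{m-1}\rd g'.
\]
The spherical characters of \cite{BLX2}, evaluated on $\id\otimes f$ and on its base change $\id\otimes\BC(f)$, are those of the unit functions multiplied by the same Hecke eigenvalue. The unit functions match \cite[Theorem~4.8]{BLX2}, and matching is equivalent to the identity of tempered spherical characters \cite[Theorem~7.11]{BLX2}. So these two functions match.

Explicitly, let $(s,x,y)$ and $(\delta,v)$ be regular semisimple, with $s\in S_m(F)$ and $\delta\in\U(V)$. Suppose that $s$ and $\delta$ have the same characteristic polynomial and that $xs^iy=\langle\delta^iv,v\rangle$ for all $i$. Then
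\begin{equation}\label{eq:hecke}
\mu(\Delta(s,x))\int_{\GL_m(F)}\widetilde f(g^{-1}sg)\Phi_0^\dag(xg,g^{-1}y)\eta(\det g)\rd g
=\int_{\U(V_0)}\BC(f)(h^{-1}\delta h)\id_\Lambda(h^{-1}v)\rd h,
\end{equation}
where the right side is zero if $V\not\simeq V_0$.

\emph{Step 2: a generating series.} Take $f=\id_{M_m(\cO_E)}t^{\val\det}$. By Tamagawa's identity, its Satake transform at a parameter $c$ is $\det(1-q^{m-1}tc)^{-1}$. By the unramified computation of the doubling integral \cite[Theorem~3.1]{Li}, the function $t^{\nu(\delta)}$ on $\U(V_0)$ has the same transform, up to $\doteq$, with $c$ the parameter of the base change. So
\[
\BC(f)(\delta)\doteq t^{\nu(\delta)} .
\]
For $s=g(g^\cc)^{-1}$, the value $\widetilde f(s)$ is the sum of $t_1^{\,\mathrm{length}(\Lambda/\cO_EM)}$ over the $\cO$-lattices $M\subset\Lambda\cap gF^m$. The largest such lattice spans $\Lambda\cap s\Lambda$, which has colength $\nu(s)$ in $\Lambda$. So
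\[
\widetilde f(s)\doteq t_1^{\nu(s)} .
\]

\emph{Step 3: the Cayley transform.} Let $Y$ lie in $M_m(F)$ or in $\Her_m$, with $Y\pm\tau$ invertible. Put $s=(Y-\tau)(Y+\tau)^{-1}$ and $e=\val\det(Y+\tau)$. Since $2\tau$ is a unit, $Y+\tau$ maps $\Lambda\cap Y^{-1}\Lambda$ onto $\Lambda\cap s^{-1}\Lambda$. Thus $\nu(s)=\nu(Y)+e$.

For the same reason, the polynomials $(T-\tau)^i(T+\tau)^{m-1-i}$ form an $\cO_E$-basis of the polynomials of degree less than $m$. So $\mu(\Delta(s,x))=(-1)^{(m-1)e}\eta(\Delta(Y,x))$. Both sides of \eqref{eq:hecke} therefore contain the factor $t^e$. We cancel it and extend to all $Y$ by local constancy. This gives, up to $\doteq$,
\[
t_1^{\nu(Y)}\sim t^{\nu(Y)} .
\]

\emph{Step 4: the Fourier transform.} The transform of the right side is $b(t,Z)$. The transform of the left side vanishes unless $Z$ is integral. For integral $Z$ it equals
\[
\sum_{Y\in M_m(F)/M_m(\cO)}t_1^{\nu(Y)}\psi(\tr YZ)
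\doteq\sum_{M\subset\cO^m}t_1^{\,\mathrm{length}(\cO^m/M)}\sum_{Y:\,YM\subset\cO^m}\psi(\tr YZ)
=\sum_jn_j(Z)(q^mt_1)^j .
\]
Replacing $t$ by $(-q)^{-m}t$ gives $Q\sim D$ up to $\doteq$.

To determine the factor, take $P$ integral with unit constant term, and $\lambda$ unimodular on $\cO[T]/(P)$. A single lattice contributes to each integral in \eqref{eq:JR}, and both integrals equal $1$. So the factor is $1$.
\end{proof}

\subsection{Descent}
Define Schwartz functions $k_j$ and $k_j'$ on $M_m(E)$ by
\[
\sum_jk_j(a)t^j=\id_{M_m(\cO_E)}(a)D(t,1-a^*a),\qquad
\sum_jk'_j(a)t^j=\id_{M_m(\cO_E)}(a)Q(t,1-aa^\cc).
\]

\begin{prop}\label{prop:descent}
For every $j$, the functions $k_j$ and $k'_j$ match weakly.
\end{prop}

\begin{proof}
The orbital integrals vanish unless $P$ is integral. For integral $P$, write $P=P_1P_2$, where $P_1$ reduces to a power of $T$ and $P_2(0)$ is a unit. Then $\cO[T]/(P)$ is a product of two rings. The parameter $\xi$ splits accordingly into $\xi_1$ and $\xi_2$, and so do its realizations. We consider the nonempty open set of $\alpha$ for which $\alpha_2\in\cO_E[T]/(P_2)$.

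The unitary orbital integral is a sum over pairs of self-dual lattices $(h\Lambda,h'\Lambda)$ with $ah\Lambda\subset h'\Lambda$. By duality $a^*h'\Lambda\subset h\Lambda$. So both lattices are stable under $A=a^*a=aa^*$. The linear orbital integral is a sum over lattices $g\Lambda$ with $a(g\Lambda)^\cc\subset g\Lambda$, and these are stable under $A=aa^\cc$.

All these lattices therefore decompose, and we may take $h$, $h'$ and $g$ block diagonal. The Weil representations, $R$, $\ddag$ and $\dag$ then factor over the two blocks. So does $\eta(\Delta(A,x))$, because the resultant of $P_1$ and $P_2$ is a unit. The operator $1-A$ is unimodular on the first block, so $D$ and $Q$ depend only on the second.

Each orbital integral is thus a product of two factors. The first is the orbital integral at $\xi_1$ of the characteristic function of the integral matrices. It is the same on both sides, by Corollary~\ref{cor:fourier}(1). The second is the orbital integral at $\xi_2$ of the functions in Lemma~\ref{lem:unit}, with $\beta(A)=D(t,1-A)$ and $\beta'(A)=Q(t,1-A)$. Since $\Delta(1-A,x)=\pm\Delta(A,x)$, Proposition~\ref{prop:siegel} shows that the hypothesis of that lemma holds. So the second factors agree as well.
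\end{proof}

\subsection{Kloosterman integrals}
For $\gamma\in G_m(F)$ put
\[
w_\gamma=\sm{0}{-(\gamma^*)^{-1}}{\gamma}{0}\in G(F),\qquad
w'_\gamma=\sm{0}{(\gamma^\cc)^{-1}}{\gamma}{0}\in S_{2m}(F).
\]
For compactly supported functions $f$ on $G(F)$ and $\widetilde f$ on $S_{2m}(F)$, define
\begin{equation}\label{eq:kl}
\begin{aligned}
k_f(\gamma)&=\int_{\Her_m^2}f(n(X)w_\gamma n(Y))\psi(\tr X+\tr Y)\rd X\rd Y,\\
k'_{\widetilde f}(\gamma)&=\mu(\det\gamma)^{-1}\int_{M_m(E)}\widetilde f(n(X)w'_\gamma n(X^\cc)^{-1})\psi_E(\tr X)\rd X .
\end{aligned}
\end{equation}
These definitions make sense at every place.

\begin{theorem}\label{thm:FL}
At an inert place, let $f=\id_{G(\cO)}$ and $\widetilde f=\id_{S_{2m}(\cO)}$. Then $k_f$ and $k'_{\widetilde f}$ match.
\end{theorem}

\begin{proof}
Both functions vanish unless $\gamma$ is integral. We shall show that if $\val\det\gamma=r\geq0$, then
\begin{equation}\label{eq:key}
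k_f(\gamma)=q^{2mr}\mathcal Fk_r(\gamma),\qquad k'_{\widetilde f}(\gamma)=q^{2mr}\mathcal Fk'_r(\gamma).
\end{equation}
The theorem then follows from Proposition~\ref{prop:descent} and Corollary~\ref{cor:fourier}(2).

\emph{The unitary side.} Put $B_j(a)=\id_{M_m(\cO_E)}(a)b_j(1-a^*a)$. Then
\[
\mathcal FB_j(\gamma)=\sum_{\substack{Y\in\Her_m(F)/\Her_m(\cO)\\ \nu(Y)=j}}\psi(\tr Y)\,g(Y),
\qquad
g(Y)=\int_{M_m(\cO_E)}\psi(-\tr aYa^*)\psi_E(\tr a\gamma^{-1})\rd a .
\]
Translate $a$ by integral matrices $a_0$ with $a_0Y$ integral. This shows that $g(Y)=0$ unless $\gamma^{-1}\Lambda\subset\Lambda+Y\Lambda$. By comparing volumes, we see that this inclusion is impossible for $j<r$. For $j=r$ it is equivalent to $\gamma\Lambda+\gamma Y\Lambda=\Lambda$.

The last condition says that $(\gamma,\gamma Y)$ is the bottom block row of an element of $G(\cO)$. Equivalently, there is an $X\in\Her_m$, unique modulo $\Her_m(\cO)$, for which
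\[
n(X)w_\gamma n(Y)=\begin{pmatrix}X\gamma&X\gamma Y-(\gamma^*)^{-1}\\ \gamma&\gamma Y\end{pmatrix}
\]
is integral. Let $B=\gamma^*X$, and let $B'$ be the upper right block. Both are integral, and
\[
\gamma^{-1}=YB-B'^*,\qquad B^*YB=B'B+X .
\]
Completing the square and diagonalizing $Y$, we find
\[
g(Y)=\psi(\tr B^*YB)\int_{M_m(\cO_E)}\psi(-\tr aYa^*)\rd a=(-q)^{-mr}\psi(\tr X).
\]
Hence $\mathcal FB_r(\gamma)=(-q)^{-mr}k_f(\gamma)$. By definition, $k_r$ is $(-q)^{-mr}B_r$ plus a linear combination of the $B_j$ with $j<r$. This proves the first identity in \eqref{eq:key}.

\emph{The linear side.} In the integral defining $k'_{\widetilde f}$ substitute $a=X\gamma$, so that $\mathrm dX=q^{2mr}\mathrm da$. We have
\[
n(X)w'_\gamma n(X^\cc)^{-1}=\begin{pmatrix}a&(1-aa^\cc)(\gamma^\cc)^{-1}\\ \gamma&-\gamma a^\cc(\gamma^\cc)^{-1}\end{pmatrix}.
\]
Let $\Lambda'$ be the lattice of integral row vectors, and let $\iota_a$ be the semilinear map $z\mapsto z^\cc a$. For a lattice $M\subset\Lambda'$, let $e_M$ be the characteristic function of the set of integral $a$ such that
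\[
\iota_aM\subset M,\qquad(1-\iota_a^2)\Lambda'\subset M .
\]
For integral $\gamma$, the matrix above is integral exactly when $e_{\Lambda'\gamma}(a)=1$. So
\[
k'_{\widetilde f}(\gamma)=(-1)^rq^{2mr}\mathcal Fe_{\Lambda'\gamma}(\gamma).
\]

The map $\iota_a$ induces a semilinear involution of $\Lambda'/(1-\iota_a^2)\Lambda'$. By Galois descent, its stable submodules of colength $r$ are counted by $n_r(1-aa^\cc)$. Thus $k'_r=(-1)^r\sum_Me_M$, where $M$ runs over the lattices of colength $r$ in $\Lambda'$.

If $M=\Lambda'\gamma'$, then $e_M$ is invariant under translation by $M_m(\cO_E)\gamma'$. So $\mathcal Fe_M(\gamma)=0$ unless $\gamma'\gamma^{-1}$ is integral. Since $\gamma$ and $\gamma'$ both have determinant of valuation $r$, this happens only if $\gamma$ is integral and $M=\Lambda'\gamma$. This proves the second identity in \eqref{eq:key}.
\end{proof}

\part{The period formula}

\section{Comparison of the relative trace formulae}

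\subsection{The place $v_1$}\label{ss:v1}
In this subsection we drop $v_1$ from the notation. Form $I=I_{2m}$, $\rr=\rr_{2m}$ and $\chi=\chi_{2m}$ in the reordered basis. Here we take $\psi_0=\psi(c\,\cdot)$ for a suitable $c$, and a uniformizer for which $\pi$ contains $\chi$.

Conjugate these objects by $d(c)=\diag(c^{2m-1},\dots,c,1)$, again in the reordered basis. Then $\chi$ agrees with the Whittaker character on $N\cap I$. A vector in $\pi$ is \emph{minimal} if it transforms by $\chi$ under $I$. The Whittaker function $W_0$ of a nonzero minimal vector is supported on $NF^\times\rr^{\mathbb Z}I$, and we may assume that $W_0(1)=1$, cf.~\cite{KL,YZ}.

\begin{lemma}\label{lem:v1}
\begin{enumerate}
\item Every $g\in\rr I$ has the form $n(X)\sm{0}{-\gamma_2^{-1}}{\gamma_1}{0}n(Y)$, where $\gamma_1\gamma_2$ has irreducible characteristic polynomial.
\item There is a $\Phi$ for which $Z(s,W_0,\Phi)$ is a nonzero constant.
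\end{enumerate}
\end{lemma}

\begin{proof}
In block form, $d(c)=\diag(cd_0,d_0)$ with $d_0$ diagonal. Conjugation by such an element normalizes $H$ and preserves the condition in (1). So it is enough to treat $c=1$.

(1) In block form $\rr=\sm{0}{1}{\rr_m}{0}$, and the diagonal blocks of the elements of $I$ lie in $I_m$. So the lower left block $\gamma_1$ of $g$ lies in $\rr_mI_m$, and the lower left block $-\gamma_2$ of $g^{-1}$ lies in $I_m$. Hence $-\gamma_1\gamma_2\in\rr_mI_m$.

(2) Let $\Phi$ be the characteristic function of $e_mI_m$. Suppose that the integrand does not vanish at $h=n(X)\diag(g,g)$. The last row of $h$ shows that $h\in NI$. So $h=nb$, where $n\in N$ and $b\in I$ is lower triangular in the reordered basis.

The regular cocharacter $d$ normalizes $H$, so both $n$ and $b$ lie in $H$. The integrand is invariant under $N\cap H$. At $b$ it equals $1$, because the lower left block of $b$ is zero, the matrix $X$ attached to $b$ is strictly lower triangular, and $\mu$ is tame. So $Z(s,W_0,\Phi)$ is the volume of a nonempty compact open set.
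\end{proof}

\subsection{Test functions}
Let $G'=\{h\in G_{2m}\mid h^\cc=\varepsilon h\varepsilon\}$. This is the conjugate of $\GL_{2m,F}$ by $\diag(1_m,\tau1_m)$. The map $x\mapsto x\varepsilon(x^\cc)^{-1}$ identifies $G_{2m}/G'$ with $S_{2m}$. Let $H'\subset G_{2m}$ consist of the elements $n(X)\diag(g,g)$ with $X\in M_m(E)$ and $g\in G_m$.

We choose $f=\otimes f_v\in C_c^\infty(G(\bA))$ and $f'=\otimes f'_v\in C_c^\infty(G_{2m}(\bA))$ as follows.
\begin{itemize}
\item At inert places, and at almost all split places, both are unit functions.
\item At every split place, $f_v(x)=\int_{\GL_{2m}(F_v)}f'_v(xh,\varepsilon h\varepsilon)\rd h$.
\item The function $f_{v_1}$ is supported on $\rr I$, with $f_{v_1}(\rr u)=\chi(u)^{-1}$. We take $f'_{v_1}=f_{v_1}\otimes f_2$, where $f_2(\varepsilon h\varepsilon)=\mathrm{vol}(I)^{-1}\chi(h)\id_I(h)$.
\end{itemize}
Both $f$ and $f'$ are cuspidal at $v_1$. The operator $\pi_{v_1}(f_{v_1})$ is a nonzero multiple of the orthogonal projection onto the minimal vectors.

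Let $\phi$ be as in Theorem~\ref{thm:main}. Put $\Phi_v=\overline{\phi_v}\otimes\phi_v$ at the split places, and $\Phi_v=\Phi_0$ at the inert places. With $K_f$ and $K_{f'}$ the automorphic kernels, define
\begin{align*}
\mathbf J(f)&=\int_{[H]^2}K_f(g',g)\overline{\Theta(g',\phi)}\Theta(g,\phi)\rd g'\rd g,\\
\mathbf I(f')&=\int_{A_+\bs[H']}\int_{[G']}K_{f'}(n(X)\diag(g,g),h)\,\psi_E(-\tr X)E(g,\Phi)\eta(\det h)\rd h\rd X\rd g .
\end{align*}

\begin{prop}\label{prop:RTF}
We have $\mathbf J(f)=\mathbf I(f')$.
\end{prop}

\begin{proof}
Put
\[
\widetilde f(x\varepsilon(x^\cc)^{-1})=\int_{G'(\bA)}f'(xh)\mu(\det xh)\rd h .
\]
At an inert place $\widetilde f_v=\id_{S_{2m}(\cO_v)}$. At a split place $\widetilde f_v(s,s^{-1})=\mu_1(\det s\varepsilon)f_v(s\varepsilon)$. It follows that at a split place
\[
k'_{\widetilde f_v}(\gamma_1,\gamma_2)=\iint f_v\Bigl(n(X)\sm{0}{-\gamma_2^{-1}}{\gamma_1}{0}n(Y)\Bigr)\psi(\tr X+\tr Y)\rd X\rd Y=k_{f_v}(\gamma_1,{}^t\gamma_2).
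\]
So the functions \eqref{eq:kl} are associated at the split places. They are elliptic at $v_1$ by Lemma~\ref{lem:v1}, and they match at the inert places by Theorem~\ref{thm:FL}.

Because of the support at $v_1$, only the rational points of $G$ and $S_{2m}$ with invertible lower left block $\gamma$ contribute. These points can be written uniquely as $n(X)w_\gamma n(Y)$ and $n(X)w'_\gamma n(X^\cc)^{-1}$ respectively. Unfolding the unipotent integrals gives
\[
\mathbf J(f)=J(k_f\otimes\phi\otimes\overline\phi),\qquad \mathbf I(f')=I(k'_{\widetilde f}\otimes\Phi).
\]
For the first equality, note that $E^m$ is the only Hermitian space that is isomorphic to $V_0$ at all inert places. For the second, note that passing from $f'$ to $\widetilde f$ introduces the factor $\mu(\det g)^2$, which is accounted for by $\mu(\det\gamma)^{-1}$ in \eqref{eq:kl}.

Only finitely many polynomials $P$ contribute, since $f$ and $\widetilde f$ have compact support. At each place, multiply both local functions by the same smooth function of $P$, equal to $1$ on this finite set and to $0$ near $P(0)=0$. At almost all places, take it to be the characteristic function of the set where $P(0)$ is a unit. This changes neither side. It makes the local functions compactly supported, and equal to $\id_{G_m(\cO_v)}$ almost everywhere. The proposition now follows from Corollary~\ref{cor:geo}.
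\end{proof}

\section{Proof of the main theorems}

\subsection{Isolating one representation}
For a cusp form $\varphi'$ on $A_+\bs[G_{2m}]$ put
\begin{align*}
\cZ(\varphi',\Phi)&=\int_{A_+\bs[H']}\varphi'(n(X)\diag(g,g))\psi_E(-\tr X)E(g,\Phi)\rd X\rd g,\\
\cP_\eta(\varphi')&=\int_{A_+\bs[G']}\varphi'(h)\eta(\det h)\rd h .
\end{align*}

\begin{lemma}\label{lem:isolate}
Suppose that $f$ and $f'$ are unit functions outside $\tS$. Then, summing over orthonormal bases, we have
\begin{equation}\label{eq:isolated}
\sum_{\varphi\in\pi}\cP(\pi(f)\varphi,\phi)\overline{\cP(\varphi,\phi)}
=\sum_{\varphi'\in\Pi}\cZ(\Pi(f')\varphi',\Phi)\overline{\cP_\eta(\varphi')} .
\end{equation}
\end{lemma}

\begin{proof}
The kernels are cuspidal. So the two sides of Proposition~\ref{prop:RTF} are absolutely convergent sums of expressions of this shape over cuspidal representations. At split places outside $\tS$ we may take $f_v$ to be any spherical function and $f'_v=f_v\otimes\id$. By linear independence of characters, the identity persists when we keep only the terms having the Satake parameters of $\pi$ at these places.

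On the linear side, only conjugate self-dual representations have $\cP_\eta\neq0$, cf.~\cite{Fl}. So by \cite{Ra} only $\Pi$ can remain.

On the unitary side, a representation that remains is supercuspidal at $v_1$. Its base change is therefore cuspidal, and it equals $\Pi$ by \cite{Ra}. This determines the components at the split places. It also determines those at the inert places, which have $G(\cO_v)$-fixed vectors. By multiplicity one \cite{Mok}, only $\pi$ remains.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
For a Whittaker function $W$ of $\pi_\tS$ put $W^\flat(g)=\overline{W(\varepsilon g\varepsilon)}$. In the reordered basis, $\varepsilon$ has alternating signs. So $W^\flat$ lies in the $\psi$-Whittaker model of the contragredient of $\pi_\tS$.

Let $\varphi'\in\Pi$ be spherical outside $\tS$, and suppose that its Whittaker function restricts to $W_1\otimes W_2^\flat$ on $G_{2m}(F_\tS)$. We use three Euler factorizations. The first is from \cite{JS}. The other two are due to Flicker and to Jacquet and Shalika, cf.~\cite{Fl} and \cite[Propositions~3.1 and~3.2]{Zh2}. They read
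\begin{align*}
\cZ(\varphi',\Phi)&=c_1\Bigl[L^\tS(\tfrac12+s,\Pi,\wedge^2\otimes\mu^{-1})\,Z_\tS(s,W_1,\overline\phi)\,\overline{Z_\tS(\bar s,W_2,\overline\phi)}\Bigr]_{s=0},\\
\cP_\eta(\varphi')&=c_2\Res_{s=1}L^\tS(s,\Pi,\As^-)\,\langle W_1,W_2\rangle,\\
\langle\varphi',\varphi'\rangle&=c_3\Res_{s=1}L^\tS(s,\Pi\times\Pi^\vee)\,\langle W_1,W_1\rangle\langle W_2,W_2\rangle .
\end{align*}
Here $Z_\tS=\prod_{v\in\tS}Z_v$, and the constants $c_i$ are positive and independent of $\Pi$. In the first formula we have substituted $X\mapsto-X$ in the integral of $W_2^\flat$. For the second, note that the Whittaker character is trivial on $N\cap G'$, and that $G'(F_\tS)=\{(h,\varepsilon h\varepsilon)\}$.

The quotient of the residue in the third formula by the residue in the second is $L^\tS(1,\Pi,\As^+)$. It is positive, because both Euler products are positive for real $s>1$ and have simple poles at $s=1$.

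Let $B(W_1,W_2)$ be the expression in square brackets, evaluated at $s=0$. It is a continuous sesquilinear form, because $\cZ$ is continuous. The formal sum $\sum_WW\otimes W^\flat$ over an orthonormal basis is invariant under $G'(F_\tS)$. Hence applying $f'_\tS$ to it gives $\sum_W\pi_\tS(f_\tS)W\otimes W^\flat$. So \eqref{eq:isolated} becomes
\[
\sum_{\varphi\in\pi}\cP(\pi(f)\varphi,\phi)\overline{\cP(\varphi,\phi)}
=\frac{C}{L^\tS(1,\Pi,\As^+)}\sum_WB(\pi_\tS(f_\tS)W,W),\qquad C=\frac{c_1c_2}{c_3}.
\]

Suppose first that $\varphi$ is finite under the maximal compact subgroups at the Archimedean places. For $v\in\tS\setminus\{v_1\}$, we can choose $f_v$ so that $\pi_v(f_v)$ is the orthogonal projection onto $\mathbb{C}\varphi_v$. Replacing $f_v$ by $f_v*f_v$, we may assume that it comes from some $f'_v$. At $v_1$, the operator is already a nonzero multiple of the corresponding projection. The last identity is then the formula of the theorem. The general case follows by continuity. \qed

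\subsection{Proof of Theorem~\ref{thm:sign}}
Belt \cite[Theorem~2.2]{Be} proved that over any local field one can choose $W$ and $\Phi$ so that $Z_v(s,W,\Phi)$ is meromorphic and does not vanish at a given point, where a pole is allowed. Make such a choice for the point $s=0$ at each $v\in\tS\setminus\{v_1\}$. At $v_1$, use Lemma~\ref{lem:v1}(2).

As $s\to0$ through real values, $\prod_{v\in\tS}|Z_v(s,W_v,\overline{\phi_v})|^2$ tends to a positive number or to $+\infty$. By Theorem~\ref{thm:main}, its product with $L^\tS(\frac12+s,\Pi,\wedge^2\otimes\mu^{-1})$ tends to a finite nonnegative limit. Hence
\[
L^\tS(\tfrac12,\Pi,\wedge^2\otimes\mu^{-1})\geq0 .
\]
Each place $v\in\tS$ is split. If $\pi_v$ is tempered, the local factor at $v$ has central value $|L(\frac12,\pi_v,\wedge^2\otimes\mu_1^{-1})|^2$, which is finite and positive. This gives the assertion about the complete $L$-function. \qed

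\end{document}
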